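\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dn}{\partial_\nu}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{question}{Question}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Obstructions to the continuity of the density of states]{Obstructions to the continuity of the density of states: the sharp moment condition in the plane}
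\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which moment conditions force the integrated density of states of a planar Schr\"odinger operator with a non-negative ergodic potential to be continuous. A finite mean is sufficient, and no weaker moment condition is. In every dimension $d\geq 2$ we construct a smooth non-negative ergodic potential, with finite moments of all orders below one, whose integrated density of states has a jump. In dimension three, a moment of order $3/2$ excludes jumps.
\end{abstract}

\maketitle

\section{Introduction}

An \emph{ergodic potential} on $\R^d$ is a random function $V_\omega(x)=v(f_x\omega)$, where $(f_x)_{x\in\R^d}$ is an ergodic measure preserving action on a probability space and $v$ is measurable. In this paper ergodic potentials are non-negative and have continuous realizations, but no upper bound is imposed. The \emph{density of states measure} of the Schr\"odinger operator $H_\omega=-\Delta+V_\omega$ on $L^2(\R^d)$ is
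\[
dN(I):=\EE\,\tr\bigl(\chi\,\one_I(H_\omega)\,\chi\bigr),
\]
where $\chi$ is the indicator of the unit cube. Its distribution function $N$ is the \emph{integrated density of states} (IDS). By the Feynman--Kac formula,
\begin{equation}\label{FK}
\int e^{-tE}\,dN(E)=\EE\, e^{-tH_\omega}(0,0)\leq (4\pi t)^{-d/2}.
\end{equation}
Thus $N$ is finite without any moment assumption. It counts the eigenvalues per unit volume of $H_\omega$ in large boxes (see~\cite{PF92}).

Thomas proved that periodic Schr\"odinger operators have no eigenvalues, so that their IDS is continuous (see~\cite{Th73}). Craig and Simon obtained the log-H\"older continuity of the IDS for ergodic operators on the line and on the lattices $\Z^d$ (see~\cite{CS83a,CS83b}), and Delyon and Souillard found a short proof of continuity on $\Z^d$ (see~\cite{DS84}). On $\R$ and on $\Z^d$, continuity does not depend on the size of the potential. For random models with a regular distribution it follows from a Wegner estimate (see~\cite{CHK07}).

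The continuity of the IDS of a general ergodic operator on $\R^d$, $d\geq2$, is Problem~14 in Simon's list~\cite{Si00}. Bourgain and Klein~\cite{BK13} established it, with a log-H\"older modulus, for bounded potentials in dimensions two and three. Klein and Tsang~\cite{KT14} extended this to $V\in L^\infty(\R^d)+L^p(\R^d)$, with $p>2$ if $d=2$ and $p>6$ if $d=3$. An ergodic potential in that class is necessarily bounded, so these theorems leave the unbounded case open, even in the plane. The classical examples of jumps concern other operators. They come from a magnetic field, as for Landau levels, or from rough coefficients for which unique continuation fails (see~\cite{Fi01}).

Recently, Duarte and Graxinha~\cite{DG25} showed how unbounded potentials destroy the regularity of the IDS on $\Z$. Two rare values of the potential, of size $v_n$ and probability about $p_n$, act as barriers around a fixed word. They trap a state in an energy window of length $O(1/v_n)$, and counting the occurrences of this pattern shows that the window has mass $\gtrsim p_n^2$. Only a moment condition ties the height of the barriers to their frequency. When it fails, so does a corresponding modulus of continuity.

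\medskip

In this work we carry that mechanism to $\R^d$, $d\geq2$, where it obstructs continuity itself. A barrier is now a hypersurface. Barriers can therefore become ever higher and ever rarer while the number of states per unit volume that they enclose stays constant. We obtain smooth ergodic potentials with
\[
\EE\,V(0)^p<\infty\quad\text{for every } 0<p<1
\]
whose IDS has a jump (Theorem~\ref{jump}). Conversely, for $d=2,3$ we prove that the IDS is continuous as soon as $\EE\,V(0)^{d/2}<\infty$ (Theorem~\ref{cont}). In the plane the two statements meet. For non-negative potentials, they decide Simon's problem under every moment condition (Corollary~\ref{sharp}).

The difficulty in the construction is that barriers leak. When two regions holding $K$ states each are joined, $K^2$ interactions have to be cancelled exactly. The joint must do this while creating essentially no new states of low energy, and in the plane its channels cannot cross. We join the regions along two mirror image routes and arrange that the states of the first region enter them with equal signs, and those of the second with opposite signs. An elementary property of totally positive matrices shows that the union inherits both features, so the procedure can be repeated indefinitely.

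Producing multiple eigenvalues with rooms and passages, and preserving them by Arnold's transversality condition, is a method of Colin de Verdi\`ere (see~\cite{CdV87,CdV88}). With it, Chen, Long and Zhang~\cite{CLZ26} recently constructed bounded planar domains whose $k$-th eigenvalue has multiplicity $k$. We do not use their result, because a stationary limit requires a doubling procedure that leaves the earlier regions almost untouched and keeps the potential bounded below. The proof of Theorem~\ref{cont} combines the complex quasi-momentum of Thomas~\cite{Th73}, subharmonicity as in Craig and Simon~\cite{CS83a}, and a decomposition due to Cwikel~\cite{Cw77}.

\section{Main Results and questions}

We borrow the term \emph{moment profile} from~\cite{DG25}, but apply the profile to the potential itself and not to a logarithm.

\begin{definition}
A \emph{moment profile} is a continuous, increasing and unbounded function $\varphi\colon[0,\infty)\to[0,\infty)$. An ergodic potential has \emph{finite $\varphi$-moment} if $\EE\,\varphi(V(0))<\infty$.
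\end{definition}

\begin{definition}
A moment profile is \emph{sublinear} if $\liminf_{r\to\infty}\varphi(r)/r=0$.
\end{definition}

The powers $r^p$ with $0<p<1$ are sublinear. So is $r/\log(e+r)$, which dominates all of them at infinity.

\begin{theorem}\label{jump}
Let $d\geq2$, let $E>0$ and let $\varphi$ be a sublinear moment profile. There is an ergodic potential $V\geq0$ on $\R^d$, with $C^\infty$ realizations and finite $\varphi$-moment, such that $dN(\{E\})>0$.
\end{theorem}

\begin{theorem}\label{cont}
Let $d\in\{2,3\}$. If $V\geq0$ is an ergodic potential on $\R^d$ with $\EE\,V(0)^{d/2}<\infty$, then its IDS is continuous.
\end{theorem}

\begin{remark}
Adding a constant extends Theorem~\ref{cont} to potentials that are bounded below. A uniform random translation extends it to $\Z^d$-ergodic potentials. Neither theorem addresses bounded potentials in dimension $d\geq4$.
\end{remark}

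\begin{corollary}\label{sharp}
For a moment profile $\varphi$, the following are equivalent:
\begin{enumerate}
\item[(a)] every ergodic potential $V\geq 0$ on $\R^2$ with finite $\varphi$-moment has a continuous IDS;
\item[(b)] $\liminf_{r\to\infty}\varphi(r)/r>0$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{eigen}
For every $d\geq2$ and $E>0$ there is a smooth ergodic potential $V\geq 0$ on $\R^d$, with finite moments of all orders $0<p<1$, such that almost surely $E$ is an eigenvalue of $H_\omega$ of infinite multiplicity.
\end{corollary}

Two questions remain.

\begin{question}
Which exponent in $[1,3/2]$ is critical in dimension three?
\end{question}

\begin{question}
Our examples are limits of periodic potentials. Can the IDS of a mixing potential on $\R^2$ have a jump?
\end{question}

\section{Proofs of the main results}

We first prove Theorem~\ref{jump}, using four lemmas from the Appendix. In that proof all functions are real. We write $H(\Omega,W)$ for $-\Delta+W$ on $\Omega$ with Dirichlet boundary conditions, and $\dn$ for the \emph{inward} normal derivative. A boundary point is \emph{flat} if the domain coincides with a half-space near it.

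\subsection*{Blocks}

\begin{definition}
A finite-dimensional subspace of $L^2(\Omega)$ is \emph{stable} if for one, hence for every, basis $(\psi_\alpha)$ the products $\psi_\alpha\psi_\beta$, $\alpha\leq\beta$, are linearly independent.
\end{definition}

This is the strong Arnold hypothesis of~\cite{CdV88}. It persists under small $L^2$ perturbations of the basis. Given an orthonormal basis of a stable space, there is a linear map $\sigma\mapsto p_\sigma$ from symmetric matrices to $C_c^\infty(\Omega)$ with
\begin{equation}\label{psigma}
\int p_\sigma\,\psi_\alpha\psi_\beta=\sigma_{\alpha\beta}.
\end{equation}

\begin{definition}
A square matrix is \emph{totally positive} if all its minors are positive. For $K\times K$ matrices we write $X\sim Y$ if both are invertible and $TX=T'Y$ for some totally positive $T,T'$.
\end{definition}

Let $D_0=(\frac18,\frac78)\times(\frac14,\frac34)^{d-1}$. The second Dirichlet eigenvalue of $-\Delta$ on $D_0$ is simple, and we denote it by $E_0$.

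\begin{definition}\label{block}
A \emph{block of size $K$} consists of an open box $D$, a function $U\in C_c^\infty(D)$, and $4K$ distinct flat points $l_i^\pm,r_i^\pm\in\partial D$, $1\leq i\leq K$, called \emph{ports}, such that:
\begin{enumerate}
\item $\ker H(D,U-E_0)$ is stable, of dimension $K$;
\item for a basis $(\psi_\alpha)$ of this kernel, the matrices
\[
L^\pm=\bigl(\dn\psi_\alpha(l_i^\pm)\bigr)_{i,\alpha},\qquad R^\pm=\bigl(\dn\psi_\alpha(r_i^\pm)\bigr)_{i,\alpha}
\]
satisfy $R^+\sim R^-$ and $L^+\sim-L^-$;
\item if $d=2$, the clockwise order of the ports is
\[
l_1^+,\dots,l_K^+,\ r_1^+,\dots,r_K^+,\ r_K^-,\dots,r_1^-,\ l_K^-,\dots,l_1^-.
\]
\end{enumerate}
\end{definition}

Condition (2) does not depend on the basis. The box $D_0$ with $U=0$ is a block of size $1$. Indeed, the normal derivative of its second eigenfunction takes both signs, so we can choose $l^+,r^+,r^-,l^-$ with the signs $+,+,+,-$.

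\subsection*{Networks of barriers}

Let $D$ be an open box and $W\in C^\infty(\R^d)$. A \emph{network} in $D$ is a finite family of disjoint connected Lipschitz open subsets of $D$, called \emph{pieces}, with the following properties.
\begin{itemize}
\item The closures of the pieces meet only along finitely many disjoint \emph{walls}. A wall is a closed flat $(d-1)$-dimensional disc in $D$ that bounds two pieces, one on each side.
\item The graph whose vertices are the pieces and whose edges are the walls is connected.
\item For two pieces $A$ and $B$, the operators $H(A,W)$ and $H(B,W)$ have stable kernels, with orthonormal bases $(\psi_\alpha)_{\alpha\in I_A}$ and $(\psi_\beta)_{\beta\in I_B}$. We extend these functions by zero.
\item Every other piece $\Omega$, called a \emph{room}, satisfies $H(\Omega,W)>0$.
\end{itemize}
Distances between pieces are measured in this graph, and $m$ is the distance from $A$ to $B$.

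Let $G_\Omega$ be the Green function of a room. For distinct flat points $x,y\in\partial\Omega$ put $k_\Omega(x,y)=\partial_{\nu_x}\partial_{\nu_y}G_\Omega(x,y)$. This kernel is smooth and symmetric, and it is positive by Hopf's lemma. If $(-\Delta+W)u=0$ in $\Omega$, with smooth boundary values $f$ compactly supported in the flat part, then $\dn u(y)=\int f(x)k_\Omega(x,y)\,dx$ at flat points outside the support of $f$.

On each wall $e$ fix a smooth probability density $w_e$, compactly supported in the interior of $e$. Given \emph{weights} $t_e>0$, set $w=\sum_e t_ew_e$ on the union $\Gamma$ of the walls, and
\[
q(u,v)=\int_D\nabla u\cdot\nabla v+Wuv,\qquad \gamma(u,v)=\int_\Gamma\frac{uv}{w}.
\]
Let $\Dc$ be the space of those $u\in H_0^1(D)$ that vanish outside the pieces and satisfy $\gamma(u,u)<\infty$. In particular the trace of $u$ vanishes where $w=0$. For $\eps>0$ and a bounded function $p$ we consider the closed form
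\begin{equation}\label{form}
h(u,v)=q(u,v)+\langle pu,v\rangle+\eps^{-1}\gamma(u,v),\qquad u,v\in\Dc .
\end{equation}
It places a barrier of strength $(\eps w)^{-1}$ on the walls.

Let $\alpha\in I_A$ and let $\Omega$ be a room at distance $j\leq m$ from $A$. Define
\[
g_\alpha^\Omega(y)=\sum\int \dn\psi_\alpha(x_1)\,w(x_1)\,k_{\Omega_1}(x_1,x_2)\,w(x_2)\cdots w(x_j)\,k_{\Omega_j}(x_j,y)\,dx .
\]
The sum is over the shortest paths $A,\Omega_1,\dots,\Omega_j=\Omega$, the point $x_i$ ranges over the $i$-th wall of the path, and $y\in\partial\Omega$ is a flat point outside these walls. Put $g_\alpha^A=\dn\psi_\alpha$. For $\beta\in I_B$ define $g_\beta^\Omega$ in the same way, starting from $B$. The \emph{interaction matrix} is the sum over the shortest paths from $A$ to $B$,
\[
M_{\alpha\beta}=\sum\int\dn\psi_\alpha(x_1)\,w(x_1)\,k_{\Omega_1}(x_1,x_2)\cdots w(x_m)\,\dn\psi_\beta(x_m)\,dx .
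\]
These expressions are polynomials in the weights. If a shortest path from $A$ to $B$ crosses the wall $e$ from $\Omega$ to $\Omega'$, then
\begin{equation}\label{dM}
t_e\,\frac{\partial M_{\alpha\beta}}{\partial t_e}=\int_e w\,g_\alpha^\Omega\,g_\beta^{\Omega'},
\end{equation}
and $M$ does not depend on the other weights.

\begin{proposition}\label{weak}
Let the weights depend smoothly on a parameter $\tau$ in an open subset of $\R^{I_A\times I_B}$. Suppose that $\tau\mapsto M$ vanishes at $\tau_0$ and has an invertible derivative there. Then for small $\eps>0$ there are $\tau_\eps$ and $p_\eps\in C_c^\infty(A\cup B)$, with $\tau_\eps\to\tau_0$ and $p_\eps\to0$ in $C^\infty$, such that:
\begin{enumerate}
\item the corresponding form \eqref{form} has a stable kernel, with a basis $(u_\alpha)_{\alpha\in I_A\cup I_B}$;
\item if the room $\Omega$ is at distance $j$ from the piece carrying $\psi_\alpha$, and $y\in\partial\Omega\setminus\Gamma$ is flat, then $\dn u_\alpha(y)=O(\eps^j)$. If $j\leq m$, then $\eps^{-j}\dn u_\alpha(y)$ converges to the value of $g_\alpha^\Omega(y)$ at $\tau_0$.
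\end{enumerate}
\end{proposition}

\begin{proof}
Use \eqref{psigma} in $A$ and in $B$ to define $a=p_{\sigma_A}+p_{\sigma_B}$, and take $p=\eps a$ in \eqref{form}. All estimates below are uniform for $\theta=(\sigma_A,\sigma_B,\tau)$ in a compact set. Let $\Yc$ be the space of $v\in\Dc$ that are $L^2$-orthogonal to every $\psi_\alpha$.

\smallskip
\noindent\emph{Step 1: reduction to a matrix.} We claim that for small $\eps$
\begin{equation}\label{apriori}
\norm{y}_{H^1}\leq C\sup\{|h(y,v)|: v\in\Yc,\ \norm{v}_{H^1}\leq1\},\qquad y\in\Yc .
\end{equation}
Otherwise there are $\eps_n\to0$, parameters $\theta_n$ and $y_n\in\Yc$ with $\norm{y_n}_{H^1}=1$ for which the supremum tends to $0$. Taking $v=y_n$ gives
\[
\norm{\nabla y_n}_2^2+\eps_n^{-1}\gamma(y_n,y_n)\leq C\norm{y_n}_2^2+o(1).
\]
By Rellich's theorem a subsequence converges weakly to some $y\neq0$. The trace of $y$ on $\Gamma$ is zero, so $y\in\bigoplus_\Omega H^1_0(\Omega)$, the sum running over the pieces. We have $q(y,v)=0$ for all $v\in\Yc$ in this direct sum, and also for $v=\psi_\alpha$. Hence $y$ is a combination of the $\psi_\alpha$. It is also orthogonal to them, a contradiction.

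On $\Yc$, normed by $(\norm{v}_{H^1}^2+\gamma(v,v))^{1/2}$, the form $h$ is a compact perturbation of a coercive form. By \eqref{apriori} and the Fredholm alternative there is a unique $u_\alpha\in\psi_\alpha+\Yc$ with $h(u_\alpha,v)=0$ for all $v\in\Yc$. The symmetric matrix
\begin{equation}\label{F}
F_{\alpha\beta}:=h(u_\alpha,u_\beta)=h(u_\alpha,\psi_\beta)=-\int_\Gamma u_\alpha\,\dn\psi_\beta+\eps\langle au_\alpha,\psi_\beta\rangle
\end{equation}
depends continuously on $\theta$. If $F=0$, the $u_\alpha$ lie in the kernel of $h$, and by \eqref{apriori} they form a basis of it.

\smallskip
\noindent\emph{Step 2: expansion in $\eps$.} On a wall, let $Ju$ be the sum of the inward normal derivatives of $u$ from the two sides. Put $u_\alpha^{-1}=0$ and $u_\alpha^0=\psi_\alpha$. Define $u_\alpha^{j+1}\in\Yc$ by
\[
u_\alpha^{j+1}=w\,Ju_\alpha^j\ \text{ on }\Gamma,\qquad
(-\Delta+W)u_\alpha^{j+1}+au_\alpha^j\in\operatorname{span}\{\psi_\beta\}\ \text{ in the pieces}.
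\]
On each piece this is a uniquely solvable Dirichlet problem; on $A$ and $B$ we use the Fredholm alternative. Inductively, the boundary data are smooth and supported in the interior of the walls, and the solutions are smooth up to the interior of the walls. They are polynomials in $\sigma_A$, $\sigma_B$ and the weights. Green's formula gives
\[
q(u_\alpha^j,v)+\langle au_\alpha^{j-1},v\rangle+\gamma(u_\alpha^{j+1},v)=0,\qquad v\in\Yc,\ j\geq0 .
\]
Since $\gamma(u^0_\alpha,\cdot)=0$, it follows that for $v\in\Yc$
\[
h\Bigl(\sum_{j=0}^n\eps^ju_\alpha^j,v\Bigr)=\eps^n\bigl(q(u_\alpha^n,v)+\langle au_\alpha^{n-1}+\eps au_\alpha^n,v\rangle\bigr).
\]
By \eqref{apriori}, for every $n$,
\begin{equation}\label{expansion}
u_\alpha=\sum_{j=0}^n\eps^ju_\alpha^j+O(\eps^n)\quad\text{in }H^1(D),
\end{equation}
and hence also in $L^2(\Gamma)$.

Measure distances from the piece carrying $\psi_\alpha$. Induction on $j$ shows two things. First, $u_\alpha^j$ vanishes on the pieces at distance greater than $j$. Second, for $1\leq j\leq m$ and a piece $\Omega'$ at distance $j$, the trace of $u_\alpha^j$ equals $w\,g_\alpha^\Omega$ on the walls that $\Omega'$ shares with pieces $\Omega$ at distance $j-1$, and is zero on the rest of $\partial\Omega'$. If $\Omega'$ is a room, it follows that $\dn u_\alpha^j=g_\alpha^{\Omega'}$ away from those walls. Together with \eqref{expansion} and boundary regularity near $y$, this will give (2) once the parameters are chosen.

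\smallskip
\noindent\emph{Step 3: solving $F=0$.} Inserting \eqref{expansion} in \eqref{F}, we find
\[
\bigl(\eps^{-1}F_{AA},\ \eps^{-1}F_{BB},\ -\eps^{-m}F_{AB}\bigr)=\bigl(\sigma_A-Z_A,\ \sigma_B-Z_B,\ M\bigr)+O(\eps),
\]
where $Z_A=(\int w\,\dn\psi_\alpha\,\dn\psi_{\alpha'})_{\alpha,\alpha'\in I_A}$ and the analogous $Z_B$ depend only on $\tau$. The leading term has a non-degenerate zero $\theta_0$ with last component $\tau_0$. By Brouwer's theorem, $F$ vanishes at some $\theta_\eps\to\theta_0$. This defines $\tau_\eps$ and $p_\eps=\eps a$.

\smallskip
\noindent\emph{Step 4: stability.} Suppose that along a sequence $\eps\to0$ there are symmetric matrices $S$ of norm one with $\sum S_{\alpha\beta}u_\alpha u_\beta=0$. In $L^2(A)$ we have $u_\alpha\to\psi_\alpha$ for $\alpha\in I_A$, and $u_\beta=O(\eps^m)$ for $\beta\in I_B$. Stability on $A$ gives $S_{AA}=O(\eps^m)$, and likewise $S_{BB}=O(\eps^m)$. Passing to a subsequence, $S_{AB}\to S^0\neq0$.

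Let $e$ be the $j$-th wall of a shortest path from $A$ to $B$, crossed from $\Omega$ to $\Omega'$. For $\alpha\in I_A$ and $\beta\in I_B$ we have, in $L^2(e)$,
\[
u_\alpha=\eps^j\bigl(wg_\alpha^\Omega+o(1)\bigr),\qquad u_\beta=\eps^{m+1-j}\bigl(wg_\beta^{\Omega'}+o(1)\bigr).
\]
Restrict the relation to $e$ and divide it by $\eps^{m+1}$. The blocks $S_{AA}$ and $S_{BB}$ contribute $O(\eps)$, so in the limit $\sum S^0_{\alpha\beta}\,w^2g_\alpha^\Omega g_\beta^{\Omega'}=0$ on $e$. By \eqref{dM}, $S^0$ is orthogonal to every $\partial M/\partial t_e$ at $\tau_0$. These derivatives span $\R^{I_A\times I_B}$, so $S^0=0$, a contradiction.
\end{proof}

\subsection*{Doubling a block}

\begin{proposition}\label{double}
Let $\varphi$ be a sublinear moment profile. Let $(A,U_A)$ and $(B,U_B)$ be two translates of a block of size $K$, whose closures are disjoint and contained in an open box $D$. Given an integer $n\geq0$ and $\delta>0$, there are $p\in C_c^\infty(D)$ and $b\in C_c^\infty(D\setminus(\overline A\cup\overline B))$ with
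\[
\norm{p}_{C^n}\leq\delta,\qquad b\geq0,\qquad\int_{\{b>0\}}\varphi(2+b)\leq1,
\]
such that $(D,\,U_A+U_B+b+p)$, with suitable ports, is a block of size $2K$.
\end{proposition}

\begin{proof}
Put $W=U_A+U_B-E_0$, which is constant outside $A\cup B$.

\smallskip
\noindent\emph{Step 1: the junction.} Let $Q$ be a small cube, with $H(Q,-E_0)>0$, and write $k=k_Q$. Take distinct flat points $x_1,\dots,x_K\in\partial Q$ and an open flat patch away from them. The Poisson kernels with poles $x_j$ are linearly independent. A combination of them whose normal derivative vanishes on the patch has zero Cauchy data there, so it vanishes identically. Hence the functions $k(\cdot,x_j)$ are linearly independent on the patch.

We can therefore choose $K$-tuples $x,y,x',y'$, in four disjoint patches, so that the $K\times K$ matrices
\[
k(x,y),\qquad k(x',x),\qquad k(y',y)
\]
are invertible. If $d=2$, we take $x,y$ on the lower side and $y',x'$ on the upper side, from left to right, and number each tuple from left to right. Place a copy $Q^+$ of the marked cube and a mirror image $Q^-$ in $D\setminus(\overline A\cup\overline B)$, with disjoint closures.

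\smallskip
\noindent\emph{Step 2: the network.} For each sign, join the ports $r^\pm$ of $A$ to the points $x$ of $Q^\pm$ by a copy of the graph of Lemma~\ref{wiring}. Join the ports $l^\pm$ of $B$ to the points $y$ of $Q^\pm$ by another copy. Then join each of the following points to a flat point of $\partial D$ by an arc, called a \emph{lead}:
\[
l^\pm\text{ of }A,\qquad y'\text{ of }Q^\pm,\qquad x'\text{ of }Q^\pm,\qquad r^\pm\text{ of }B .
\]
The ends of the first $2K$ leads are the new ports $l^\pm$, and the ends of the last $2K$ are the new ports $r^\pm$.

\begin{figure}[ht]
\setlength{\unitlength}{1mm}
\begin{picture}(90,53)
\put(0,0){\framebox(40,8){$l^+\qquad A\qquad r^+$}}
\put(50,0){\framebox(40,8){$l^+\qquad B\qquad r^+$}}
\multiput(8,8)(74,0){2}{\line(0,1){38}}
\multiput(32,8)(26,0){2}{\line(0,1){5}}
\put(27,13){\framebox(10,8){$T^+$}}
\put(53,13){\framebox(10,8){$S^+$}}
\multiput(32,21)(26,0){2}{\line(0,1){7}}
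\put(25,28){\framebox(40,10){$Q^+$}}
\multiput(32,38)(26,0){2}{\line(0,1){8}}
\put(33,24){$x$}\put(59,24){$y$}
\put(33,40){$y'$}\put(59,40){$x'$}
\put(0,46){\line(1,0){90}}
\put(13,48){new $l^+$}\put(63,48){new $r^+$}
\end{picture}
\caption{The upper half of the network. Each vertical line stands for $K$ parallel arcs. The lower half is its mirror image.}\label{fig}
\end{figure}

All this can be done without crossings. For $d\geq3$ it follows from general position. For $d=2$, Figure~\ref{fig} shows a planar drawing. By Definition~\ref{block}(3), the marked points on $A$, $B$ and $Q^\pm$ have the same cyclic orders as in the drawing. An orientation preserving homeomorphism thus carries the drawing into $D$, and the new ports again satisfy Definition~\ref{block}(3).

Make the arcs polygonal and thicken them. Each lead becomes one room, which coincides with $D$ near its port. Each vertex of the four graphs becomes one room, and each edge becomes one wall. The walls on $A$, $B$ and $Q^\pm$ are centred at the marked points. If the rooms are thin enough, then $H(\Omega,-E_0)>0$ for each of them. Together with $A$, $B$ and $Q^\pm$ they form a network. The rooms $Q^\pm$ lie at the same distance $j_0\geq2$ from $A$ and from $B$, and $m=2j_0$.

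\smallskip
\noindent\emph{Step 3: the weights.} Let each $w_e$ be supported within distance $\rho$ of the centre of its wall. As $\rho\to0$, the polynomials $M$ and $g_\alpha^\Omega$ converge to those obtained by replacing $w_e$ with a point mass. We compute these limits.

Give weight $1$ to the walls of the leads. The room at a vertex contributes to a path a positive factor $k_\Omega$, which depends on the incoming and outgoing edges. One of these two edges is determined by the vertex, so the factor can be absorbed in the weight of the other. By Lemma~\ref{wiring}, we can make the graphs leaving $A$ transmit any totally positive matrices $T^\pm$, and those leaving $B$ any totally positive matrices $S^\pm$. The weights depend smoothly on these matrices. Then
\[
M=(T^+R^+)^{\mathsf T}\,k(x,y)\,S^+L^+\;+\;(T^-R^-)^{\mathsf T}\,k(x,y)\,S^-L^- .
\]
By Definition~\ref{block}(2) there are totally positive $T_0$, $T^-$, $S^\pm$ with
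\[
T_0R^+=T^-R^-=:X,\qquad S^+L^+=-S^-L^-=:Y .
\]
Take $T^+=T_0+\tau$ with $\tau$ small. This gives $M=(\tau R^+)^{\mathsf T}k(x,y)Y$, an invertible linear function of $\tau$.

Consider next the normal derivatives at the new ports. Divide them by $\eps$ on the leads attached to $A$ or $B$, and by $\eps^{j_0+1}$ on the leads attached to $Q^\pm$. For point masses and $\tau=0$, the limits described in Proposition~\ref{weak}(2) are, up to a positive factor in each row,
\[
\widetilde L^\pm=\begin{bmatrix}L^\pm&0\\ k(y',x)X&\pm k(y',y)Y\end{bmatrix},\qquad
\widetilde R^\pm=\begin{bmatrix}k(x',x)X&\pm k(x',y)Y\\0&R^\pm\end{bmatrix}.
\]
Comparing diagonal blocks and applying Lemma~\ref{match}(2), we obtain
\begin{equation}\label{newmatch}
\widetilde R^+\sim\widetilde R^-,\qquad\widetilde L^+\sim-\widetilde L^- .
\end{equation}

\smallskip
\noindent\emph{Step 4: three approximations.} By Lemma~\ref{match}(1), the relations \eqref{newmatch} survive small perturbations and positive rescalings of the rows.

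First fix $\rho$ small. By the inverse function theorem, $M$ has a non-degenerate zero $\tau_0$ close to $0$, at which the limiting port matrices still satisfy \eqref{newmatch}.

Next fix $\eps$ small. Proposition~\ref{weak} gives a form $h$ with $\norm{p_\eps}_{C^n}<\delta/2$, whose kernel is stable, has dimension $2K$, and has port matrices satisfying \eqref{newmatch}.

Finally, let $O$ be obtained from $D$ by removing $\overline A$, $\overline B$ and small closed balls around the new ports. By Lemma~\ref{smooth}, $h$ is a limit of the forms of operators $H(D,W+p_\eps+b_i)$, where $0\leq b_i\in C_c^\infty(O)$ satisfies the required integral bound. By Lemma~\ref{persist} there are $p_i'\in C_c^\infty(D)$, tending to $0$ in $C^\infty$, such that $H(D,W+p_\eps+b_i+p_i')$ has a stable kernel of dimension $2K$, with a basis converging to $(u_\alpha)$ in $L^2$. The $b_i$ vanish on a fixed neighbourhood of the ports. By boundary regularity, the normal derivatives at the ports converge as well. For large $i$ the functions $b=b_i$ and $p=p_\eps+p_i'$ have all the stated properties.
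\end{proof}

\begin{proof}[Proof of Theorem~\ref{jump}]
Replacing $V(x)$ by $s^2V(sx)$ multiplies energies by $s^2$, and $\varphi(s^2\,\cdot)$ is sublinear whenever $\varphi$ is. So we may assume $E=E_0+1$.

Let $\Lambda_0=\Z^d$, and obtain the lattice $\Lambda_{n+1}$ from $\Lambda_n$ by doubling one period, running cyclically through the coordinate directions. Let $C_n$ be the fundamental box of $\Lambda_n$ with lowest corner at the origin. Its volume is $2^n$. For $n\geq1$ let $D_n$ be the set of points of $C_n$ at distance greater than $2^{-n-3}$ from $\partial C_n$. Then $D_{n+1}$ contains the disjoint closures of exactly two $\Lambda_n$-translates of $D_n$.

Start from the block $(D_0,0)$. Proposition~\ref{double} yields blocks $(D_n,U_n)$ of size $2^n$, where $U_{n+1}$ is the sum of two translates of $U_n$ and of $b_n+p_n$, with $\norm{p_n}_{C^n}\leq2^{-n-1}$. Set
\[
V_n=1+\sum_{\lambda\in\Lambda_n}U_n(\cdot-\lambda)\geq0 .
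\]
The difference $V_{n+1}-V_n$ is the $\Lambda_{n+1}$-periodization of $b_n+p_n$. The periodization of $b_n$ is supported in $(D_{n+1}+\Lambda_{n+1})\setminus(D_n+\Lambda_n)$, and these sets are pairwise disjoint.

As probability space take the compact group $\varprojlim\R^d/\Lambda_n$ with its Haar measure, and write its points as $\omega=(\omega_n)$. The image of $\R^d$ is dense, so $\R^d$ acts ergodically by translations. A fixed ball fails to lie in a single component of $D_n+\Lambda_n-\omega_n$ with probability $O(2^{-n/d})$. By the Borel--Cantelli lemma, on an invariant set of full measure every ball lies in such a component for all large $n$. From then on only the $p_n$ change the potential on that ball. Hence
\[
V_\omega(x):=\lim_{n\to\infty}V_n(x+\omega_n)
\]
converges in $C^\infty_{\mathrm{loc}}$ and defines a smooth ergodic potential $V\geq0$. Since the barriers have disjoint supports and $\sum\norm{p_n}_\infty\leq1$,
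\[
\EE\,\varphi(V(0))\leq\varphi(2)+\sum_{n\geq0}2^{-n-1}\int_{\{b_n>0\}}\varphi(2+b_n)\leq\varphi(2)+1 .
\]

Let $dN_n$ be $2^{-n}$ times the eigenvalue counting measure of $H(D_n,V_n)$. By construction $dN_n(\{E\})=1$. As $\omega_n$ is uniform on a torus of volume $2^n$, the Feynman--Kac formula gives
\[
\int e^{-tE'}dN_n(E')=(4\pi t)^{-d/2}\,\EE\Bigl[e^{-\int_0^tV_n(\zeta_s+\omega_n)ds}\,\one\{\zeta+\omega_n\subset D_n+\Lambda_n\}\Bigr],
\]
where $\zeta$ is an independent Brownian bridge from $0$ to $0$. The range of $\zeta$ is compact, so by dominated convergence the right side tends to the Laplace transform \eqref{FK} of $dN$. Thus $dN_n\to dN$ vaguely. Since $\{E\}$ is compact,
\[
dN(\{E\})\geq\limsup_{n\to\infty}dN_n(\{E\})=1 .\qedhere
\]
\end{proof}

\subsection*{Continuity under a moment condition}

From now on $d\in\{2,3\}$ and $\EE\,V(0)^{d/2}<\infty$. For an integer $\ell\geq 1$, restrict $V_\omega$ to $[0,\ell)^d$ and regard it as a bounded function on the torus $\R^d/\ell\Z^d$. On this torus, for $z\in\C$, let
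\[
H_\ell(z)=(-i\partial_1+z)^2-\partial_2^2-\dots-\partial_d^2+V_\omega ,
\]
with domain $H^2$. Frequencies $\xi$ range over $(2\pi/\ell)\Z^d$.

\begin{lemma}\label{torus}
Almost surely, for every sequence of real numbers $z_\ell$, the eigenvalue counting measures of $H_\ell(z_\ell)$, divided by $\ell^d$, converge vaguely to $dN$.
\end{lemma}

\begin{proof}
For real $z$, the operator $H_\ell(z)$ is gauge equivalent to $-\Delta+V_\omega$ on the cube with quasi-periodic boundary conditions. Paths that do not reach the boundary of the cube contribute equally to the Feynman--Kac formulas for $e^{-tH_\ell(z)}(x,x)$ and $e^{-tH_\omega}(x,x)$. Since $V\geq0$, the remaining paths contribute at most what they do for $V=0$ and $z=0$, and this integrates to $O(\ell^{d-1})$ over the cube. The ergodic theorem now gives the convergence of the Laplace transforms.
\end{proof}

\begin{proposition}\label{thomas}
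Given $E\geq0$ and $\eta>0$, there is $\kappa>0$ with the following property. Almost surely, for all large $\ell$,
\[
\norm{(H_\ell(i\kappa)-E)u}\geq\tfrac12\norm{u}
\]
for all $u$ in a subspace of $H^2$ of codimension at most $\eta\ell^d$.
\end{proposition}

\begin{proof}
Let $\kappa^2\geq E+1$. We have $H_\ell(i\kappa)-E=P+V$, where $P$ is the Fourier multiplier
\[
P(\xi)=|\xi|^2-\kappa^2-E+2i\kappa\xi_1 .
\]
In this proof $C$ denotes absolute constants. The set $\{\xi\in\R^d:|\xi|\leq3\kappa,\ |P|\leq s\}$ has volume at most $C\kappa^{d-4}s^2$. This is clear for $s\geq\kappa^2/2$. For smaller $s$ we have $|\xi_1|\leq s/(2\kappa)$, and each section with $\xi_1$ fixed has measure at most $Cs\kappa^{d-3}$.

Call $\xi$ \emph{low} if $|\xi|\leq2\kappa$, so that $|P(\xi)|\leq10\kappa^2$. For $\ell$ large in terms of $\kappa$, and all $s\geq1$, there are then at most $C\ell^d\kappa^{d-4}s^2$ low frequencies with $|P|\leq s$. Let $g=|P|^{-1/2}$ at the low frequencies with $|P|>1$, and $g=0$ elsewhere. Dyadic summation gives, for all $s\geq0$,
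\begin{equation}\label{sum}
\sum_{|P(\xi)|\leq s}g(\xi)^2\leq C\ell^d\kappa^{d-4}\min(s,\kappa^2).
\end{equation}

We split the operator $S=V^{1/2}g$ as in~\cite{Cw77}. Let $a_j$ be the restriction of $V^{1/2}$ to the set where its value lies in $[2^j,2^{j+1})$, and define $g_k$ from $g$ in the same way. By orthogonality, $\sum_{j+k=n}a_jg_k$ has norm at most $2^{n+2}$. The terms with $j+k\leq-6$ therefore add up to an operator of norm at most $1/8$. In the other terms $|P(\xi)|\leq2^{10}V(x)$. By \eqref{sum}, their sum $S'$ satisfies
\[
\norm{S'}_{HS}^2\leq C\kappa^{d-4}\int_{[0,\ell)^d}V\min(V,\kappa^2).
\]
At most $16\norm{S'}_{HS}^2$ singular values of $S'$ exceed $1/4$. So $\norm{Sv}\leq\frac12\norm{v}$ on a subspace $\mathcal V$ whose codimension is at most this number.

Write $u=u_0+u_1$, where $u_0$ is the low frequency part. Put $v=|P|^{1/2}u_0$ and let $\Theta$ be the multiplier $P/|P|$, taken to be $1$ where $P=0$. We require that $u_0$ have no frequencies with $|P|\leq1$, and that $v,\Theta v\in\mathcal V$. Then $V^{1/2}u_0=Sv$ and $V^{1/2}\Theta u_0=S\Theta v$ have norm at most $\frac12\norm{v}$. Let $X=\norm{V^{1/2}u_1}$. Since $\re P\geq1$ at the frequencies that are not low,
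\begin{align*}
\re\langle(P+V)u,\Theta u_0+u_1\rangle&\geq\norm{v}^2+\norm{u_1}^2+X^2-X\norm{v}-\tfrac14\norm{v}^2\\
&\geq\tfrac12\norm{v}^2+\norm{u_1}^2\geq\tfrac12\norm{u}^2 .
\end{align*}
As $\norm{\Theta u_0+u_1}=\norm{u}$, this gives the stated inequality.

By the ergodic theorem, the number of conditions imposed on $u$, divided by $\ell^d$, has upper limit at most
\[
C\kappa^{d-4}+C\,\EE\bigl[\kappa^{d-4}V(0)\min(V(0),\kappa^2)\bigr].
\]
The integrand is bounded by $V(0)^{d/2}$ and tends to $0$ as $\kappa\to\infty$. By dominated convergence, the total is less than $\eta$ for large $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cont}]
Suppose that $\mu=dN(\{E\})>0$. Take $\kappa$ from Proposition~\ref{thomas} with $\eta=\mu/4$. Fix a typical $\omega$ and $0<\delta<1/e$. The constants $C$ below do not depend on $\delta$ or $\ell$. By Lemma~\ref{torus}, for large $\ell$ and every real $z$, the operator $H_\ell(z)$ has at least $\mu\ell^d/2$ eigenvalues in $(E-\delta,E+\delta)$.

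The operator $Z=H_\ell(i\kappa)-E$ has compact resolvent, hence index zero, so $Z=\Xi|Z|$ with $\Xi$ unitary. Let $J=\Xi\,\one_{[0,1/2)}(|Z|)$. Then
\[
\operatorname{rank}J\leq\mu\ell^d/4,\qquad\norm{J}\leq1,\qquad\norm{(Z+J)^{-1}}\leq2 .
\]
Put $\lambda=4\kappa^2+1$ and consider the strip $0\leq\im z\leq2\kappa$. Since $V\geq0$, the real part of $H_\ell(z)+\lambda$ is at least the multiplier $\Pi=|\xi+(\re z)e_1|^2+1$. Hence $G(z)=(H_\ell(z)+\lambda)^{-1}$ satisfies $\norm{\Pi^{1/2}G(z)\Pi^{1/2}}\leq1$. As $d\leq3$,
\[
\norm{G(z)}_{HS}^2\leq\tr\Pi^{-2}\leq C\ell^d .
\]
Define
\[
X(z)=(J-E-\lambda)G(z),\qquad\text{so that}\qquad 1+X(z)=(H_\ell(z)-E+J)G(z).
\]
The regularized determinant $\Phi(z)=\det_2(1+X(z))$ is holomorphic on the strip (see~\cite[Chapter 9]{Si05}). If $x_j$ are the eigenvalues of $X$ and $s_j^2$ those of $(1+X)^*(1+X)$, then
\begin{equation}\label{det}
\Phi=\prod_j(1+x_j)e^{-x_j},\qquad|\Phi|^2=e^{\norm{X}_{HS}^2}\prod_js_j^2e^{1-s_j^2}.
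\end{equation}
The second identity is immediate for $X$ of finite rank and extends by continuity. Each factor $s^2e^{1-s^2}$ is at most $1$. So $\log|\Phi|\leq C\ell^d$ on the whole strip.

Let $z$ be real. The spectral subspace of $H_\ell(z)$ for $(E-\delta,E+\delta)$ meets $\ker J$ in dimension at least $\mu\ell^d/4$. For $u$ in the intersection and $v=(H_\ell(z)+\lambda)u$,
\[
\norm{(1+X(z))v}=\norm{(H_\ell(z)-E)u}\leq\delta\norm{v}.
\]
Thus at least $\mu\ell^d/4$ of the factors $s_j^2e^{1-s_j^2}$ are at most $e\delta^2\leq\delta$, and
\[
\log|\Phi(z)|\leq\ell^d\bigl(C+\tfrac{\mu}{8}\log\delta\bigr),\qquad z\in\R .
\]

At $z=i\kappa$, the inverse $(1+X)^{-1}=1+(\lambda+E-J)(Z+J)^{-1}$ has norm at most $C$. Therefore $|1+x_j|\geq1/C$, and $\log|(1+x_j)e^{-x_j}|\geq-C|x_j|^2$. Since $\sum|x_j|^2\leq\norm{X}_{HS}^2$, the first identity in \eqref{det} gives $\log|\Phi(i\kappa)|\geq-C\ell^d$.

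The point $i\kappa$ lies on the middle line of the strip. The three lines theorem yields
\[
-C\leq C+\tfrac{\mu}{16}\log\delta ,
\]
which is false for small $\delta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{sharp}]
If (b) holds, then $r\leq C(1+\varphi(r))$, and Theorem~\ref{cont} gives (a). If (b) fails, then $\varphi$ is sublinear, and (a) fails by Theorem~\ref{jump}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{eigen}]
Apply Theorem~\ref{jump} with $\varphi(r)=r/\log(e+r)$. By the ergodic theorem, the projection $\one_{\{E\}}(H_\omega)$ almost surely has positive trace per unit volume. Its rank is therefore infinite.
\end{proof}

\begin{remark}
The heights of the barriers in Proposition~\ref{double} come from compactness arguments, and we have no upper bound for them. The sublinear moment stays finite because a barrier can be concentrated on a very small set without changing its integral. Theorem~\ref{cont} shows that in the plane no other choice of barriers could give a finite mean.
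\end{remark}

\section{Appendix: Some linear algebra and perturbation facts}

\subsection*{Total positivity}

A matrix is \emph{totally non-negative} if all its minors are non-negative. Products and direct sums preserve this property. By the Cauchy--Binet formula, the product of a totally positive matrix and an invertible totally non-negative matrix is totally positive.

An \emph{elementary matrix} with parameter $s>0$ is obtained from the identity by replacing one entry, on the diagonal or next to it, by $s$. We use two classical facts, which go back to Whitney and Loewner (see~\cite{FZ00}).
\begin{enumerate}
\item[(T1)] A suitable fixed product of $K^2$ elementary matrices defines a diffeomorphism from $(0,\infty)^{K^2}$ onto the open set of totally positive $K\times K$ matrices.
\item[(T2)] The totally non-negative elements of the group of unipotent upper triangular matrices have non-empty interior in that group.
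\end{enumerate}

\begin{lemma}\label{match}
\begin{enumerate}
\item The set of pairs with $X\sim Y$ is open. It is preserved when the rows of $X$ or of $Y$ are multiplied by positive numbers.
\item Let $X$ and $Y$ be both block upper triangular or both block lower triangular, with diagonal blocks $X_1\sim Y_1$ and $X_2\sim Y_2$. Then $X\sim Y$, whatever the off-diagonal blocks are.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The relation says that $T'YX^{-1}$ is totally positive for some totally positive $T'$, which is an open condition. Positive diagonal factors can be absorbed in $T$ and $T'$.

(2) Consider the upper triangular case; the other is analogous. Multiply $X$ and $Y$ on the left by direct sums of totally positive matrices, so that their diagonal blocks become equal. The resulting matrices satisfy $Y'=ZX'$ with $Z$ unipotent upper triangular. Let $N_0$ be an interior point as in (T2), and let $\Delta_s=\operatorname{diag}(s^{-1},s^{-2},\dots)$. As $s\to\infty$ we have $\Delta_s^{-1}Z\Delta_s\to I$. For large $s$, both
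\[
N_s=\Delta_sN_0\Delta_s^{-1}\qquad\text{and}\qquad N_sZ=\Delta_s\bigl(N_0\,\Delta_s^{-1}Z\Delta_s\bigr)\Delta_s^{-1}
\]
are therefore invertible and totally non-negative. Multiplying the identity $(N_sZ)X'=N_sY'$ on the left by any totally positive matrix gives $X\sim Y$.
\end{proof}

The next lemma is the usual planar network form of (T1).

\begin{lemma}\label{wiring}
There is a planar directed graph, with $K$ entering and $K$ leaving edges numbered from left to right, such that:
\begin{enumerate}
\item its vertices are arranged in one or more layers, the entering edges end in the first layer, the leaving edges start in the last, and every other edge goes from a layer to the next;
\item every vertex has incoming and outgoing edges, and for at least one of the two kinds it has exactly one;
\item for every totally positive $T$ there are positive edge weights, depending smoothly on $T$, such that $T_{ij}$ is the sum, over the paths from the $j$-th entering edge to the $i$-th leaving edge, of the products of the weights.
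\end{enumerate}
\end{lemma}

\begin{proof}
Start with $K$ parallel wires of weight $1$, with a vertex on each wire in each layer. A diagonal elementary matrix is obtained by giving weight $s$ to one edge. An off-diagonal one takes two layers: a wire splits in the first, and the new branch, of weight $s$, merges with a neighbouring wire in the second. Concatenate these graphs according to (T1).
\end{proof}

\subsection*{Stable kernels}

Fix a box $D$ and $c\geq0$. We consider closed symmetric forms $h$ whose domain is a subspace of $H_0^1(D)$, not necessarily dense in $L^2(D)$, and which satisfy $h(u,u)\geq\norm{\nabla u}_2^2-c\norm{u}_2^2$. Put $h(u,u)=\infty$ outside the domain. The \emph{resolvent} $G_h$ maps $f\in L^2(D)$ to the minimizer of
\[
h(u,u)+(c+1)\norm{u}_2^2-2\langle f,u\rangle .
\]
It is compact and self-adjoint, and $\ker h$ is its eigenspace for the eigenvalue $1/(c+1)$. We write $h_i\to h$ if $\norm{G_{h_i}-G_h}\to0$.

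The following lemma is a version of the transversality principle of~\cite{CdV88}.

\begin{lemma}\label{persist}
Suppose that $h_i\to h$ and that $\ker h$ is stable. Then there are $p_i\in C_c^\infty(D)$, tending to $0$ in $C^\infty$, such that for large $i$ the kernel of $h_i+p_i$ is stable and has a basis converging in $L^2$ to a given basis of $\ker h$.
\end{lemma}

\begin{proof}
We may assume that the given basis $(\psi_\alpha)$ is orthonormal. Take $p_\sigma$ as in \eqref{psigma}. For small $\sigma$, the resolvent of $h_i+p_\sigma$ is $(1+G_{h_i}p_\sigma)^{-1}G_{h_i}$. It converges, uniformly in $\sigma$, to the resolvent of $h+p_\sigma$. So do the spectral projections for a small interval around $1/(c+1)$, and their rank is $\dim\ker h$.

Project the $\psi_\alpha$ and orthonormalize them. Let $F_i(\sigma)$ and $F(\sigma)$ be the matrices of $h_i+p_\sigma$ and $h+p_\sigma$ in the resulting bases. They are continuous in $\sigma$, and $F_i\to F$ uniformly. First order perturbation theory gives $F(\sigma)=\sigma+O(|\sigma|^2)$. For each small $r>0$ and all large $i$, the map $\sigma\mapsto\sigma-F_i(\sigma)$ thus sends the ball of radius $r$ into itself. By Brouwer's theorem there are $\sigma_i\to0$ with $F_i(\sigma_i)=0$. Take $p_i=p_{\sigma_i}$. The bases converge to $(\psi_\alpha)$, so the kernels are stable for large $i$.
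\end{proof}

\subsection*{Smoothing the barriers}

We use a standard criterion for $h_i\to h$. It suffices that $h_i(u,u)\to h(u,u)$ on the domain of $h$, and that $\liminf h_i(u_i,u_i)\geq h(u,u)$ whenever $u_i\to u$ weakly in $H_0^1(D)$. Indeed, if $f_i\to f$ weakly in $L^2$, the minimizers $G_{h_i}f_i$ are bounded in $H_0^1(D)$, and the two conditions force every weak limit to be $G_hf$. By Rellich's theorem $\norm{(G_{h_i}-G_h)f_i}_2\to0$, which gives convergence in norm.

\begin{lemma}\label{smooth}
Let $h$ be the form \eqref{form} of a network and let $\varphi$ be a sublinear moment profile. Let $O\subset D$ be an open set that contains almost every point of $D$ outside the pieces, and a one-sided collar of each wall. Then $h$ is a limit of the forms of operators $H(D,W+p+b)$ with
\[
0\leq b\in C_c^\infty(O),\qquad\int_{\{b>0\}}\varphi(2+b)\leq1 .
\]
\end{lemma}

\begin{proof}
Convergence of forms is defined by a norm, so we may approximate in three successive stages, applying the criterion each time.

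Let $\mathcal E$ be the complement of the pieces in $D$. On $H^1_0(D)$ the forms
\[
q(u,u)+\langle pu,u\rangle+i\int_{\mathcal E}u^2+\int_\Gamma\min\bigl(i,(\eps w)^{-1}\bigr)u^2,\qquad i=1,2,\dots,
\]
are weakly lower semicontinuous and increase to $h$. Hence they converge to $h$.

Next, spread the bounded density on each wall uniformly over a collar of thickness $s$ inside $O$. The traces of $u$ on two parallel hyperplanes at distance at most $s$ differ in $L^2$ by at most $s^{1/2}\norm{\nabla u}_2$, and the trace map is compact. So the criterion applies as $s\to0$. It remains to approximate the form of $H(D,W+p+b_0)$, where $b_0\geq0$ is bounded and vanishes almost everywhere outside $O$.

Since $\varphi$ is sublinear, there is $\lambda>\norm{b_0}_\infty$ with $\varphi(2+\lambda)\int b_0\leq\lambda$. Take a fine cubic grid. In each grid cube $Q\subset O$, replace $b_0$ by a smooth function with values in $[0,\lambda]$, supported in a concentric cube of volume $\lambda^{-1}\int_Qb_0$, and with nearly the same integral. Put $b=0$ elsewhere. As the mesh and the relative errors in the integrals tend to $0$, these functions converge to $b_0$ in the weak-$*$ topology of $L^\infty$, and the criterion applies once more. Finally,
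\[
\int_{\{b>0\}}\varphi(2+b)\leq\varphi(2+\lambda)\,\lambda^{-1}\int b_0\leq1 .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{BK13} J. Bourgain and A. Klein, \emph{Bounds on the density of states for Schr\"odinger operators}, Invent. Math. \textbf{194} (2013), 41--72.

\bibitem{CLZ26} Z. Chen, C.-G. Long and S. Zhang, \emph{Sharp universal bound on the multiplicity of Dirichlet, Neumann, and Robin eigenvalues on bounded plane domains}, arXiv:2611.39408.

\bibitem{CdV87} Y. Colin de Verdi\`ere, \emph{Construction de laplaciens dont une partie finie du spectre est donn\'ee}, Ann. Sci. \'Ecole Norm. Sup. \textbf{20} (1987), 599--615.

\bibitem{CdV88} Y. Colin de Verdi\`ere, \emph{Sur une hypoth\`ese de transversalit\'e d'Arnold}, Comment. Math. Helv. \textbf{63} (1988), 184--193.

\bibitem{CHK07} J.-M. Combes, P. D. Hislop and F. Klopp, \emph{An optimal Wegner estimate and its application to the global continuity of the integrated density of states for random Schr\"odinger operators}, Duke Math. J. \textbf{140} (2007), 469--498.

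\bibitem{CS83a} W. Craig and B. Simon, \emph{Subharmonicity of the Lyaponov index}, Duke Math. J. \textbf{50} (1983), 551--560.

\bibitem{CS83b} W. Craig and B. Simon, \emph{Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices}, Comm. Math. Phys. \textbf{90} (1983), 207--218.

\bibitem{Cw77} M. Cwikel, \emph{Weak type estimates for singular values and the number of bound states of Schr\"odinger operators}, Ann. of Math. \textbf{106} (1977), 93--100.

\bibitem{DS84} F. Delyon and B. Souillard, \emph{Remark on the continuity of the density of states of ergodic finite difference operators}, Comm. Math. Phys. \textbf{94} (1984), 289--291.

\bibitem{DG25} P. Duarte and T. Graxinha, \emph{Obstructions to the regularity of the Lyapunov exponents for non-compact random Schr\"odinger cocycles}, arXiv preprint, 2025.

\bibitem{Fi01} N. Filonov, \emph{Second-order elliptic equation of divergence form having a compactly supported solution}, J. Math. Sci. \textbf{106} (2001), 3078--3086.

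\bibitem{FZ00} S. Fomin and A. Zelevinsky, \emph{Total positivity: tests and parametrizations}, Math. Intelligencer \textbf{22} (2000), 23--33.

\bibitem{KT14} A. Klein and C. S. S. Tsang, \emph{Local behavior of solutions of the stationary Schr\"odinger equation with singular potentials and bounds on the density of states of Schr\"odinger operators}, arXiv:1408.7111.

\bibitem{PF92} L. Pastur and A. Figotin, \emph{Spectra of random and almost-periodic operators}, Springer, 1992.

\bibitem{Si00} B. Simon, \emph{Schr\"odinger operators in the twenty-first century}, Mathematical Physics 2000, Imperial College Press, 2000, 283--288.

\bibitem{Si05} B. Simon, \emph{Trace ideals and their applications}, 2nd ed., Amer. Math. Soc., 2005.

\bibitem{Th73} L. E. Thomas, \emph{Time dependent approach to scattering from impurities in a crystal}, Comm. Math. Phys. \textbf{33} (1973), 335--343.

\end{thebibliography}

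\end{document}
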